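\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage{array}
\usepackage{float}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}

\newcommand{\Arn}{\operatorname{Arn}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tM}{\widetilde{M}}

\title{On the Conley conjecture for uniruled manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

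\begin{document}

\begin{abstract}
We prove that every Hamiltonian diffeomorphism of $T^{2m}\times\mathbb{C}P^k$, $m\ge 1$, has infinitely many periodic points. The same holds for sphere bundles over surfaces of positive genus, and for the product of such a surface with any closed monotone manifold. More generally, it holds for every closed semipositive manifold which has a regular cover, with residually finite deck group, in which all compact sets are displaceable. No non-degeneracy is assumed.
\end{abstract}

\maketitle

\begin{quote}
\emph{What makes these periodic solutions so precious to us is that they are, so to speak, the only breach through which we may try to penetrate a place hitherto deemed unapproachable.} -- \emph{Henri Poincar\'e}
\end{quote}

\section{Introduction}

\subsection{Fixed points and periodic points}
Let $(M,\omega)$ be a closed connected symplectic manifold. Following Blakey and Krutowski \cite{BK26}, write $\Arn(M)$ for the least number of fixed points that a Hamiltonian diffeomorphism of $M$ can have. Arnold expected this number to be at least $\Crit(M)$, the least number of critical points of a smooth function. That is false \cite{Jia26,OAI26}. It fails by a large margin on certain flag varieties \cite{BK26}, and there are manifolds with $\Arn(M)=1$ \cite{JY26}.

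These counterexamples concern a single iterate. One may therefore ask what remains true when the map is iterated, that is, ask for the value of
\begin{equation}
\Per(M)=\min_{\varphi\in\Ham(M)}\#\bigcup_{k\ge1}\mathrm{Fix}(\varphi^k)\in\mathbb{N}\cup\{\infty\}.
\end{equation}
One says that the \emph{Conley conjecture} holds for $M$ if $\Per(M)=\infty$. It holds for tori. It fails for flag varieties, where a generic element of a maximal torus has finitely many periodic points.

Between these two cases lie the products $T^{2m}\times\mathbb{C}P^k$. On them even Arnold's bound $2m+k+1$ has resisted proof: Oh \cite{Oh90} obtained $k+1$ fixed points, see the discussion in \cite{BK26}. We show that
\begin{equation}
\Per(T^{2m}\times\mathbb{C}P^k)=\infty\qquad(m\ge1).
\end{equation}
This is a special case of Theorem~\ref{thm: main}, which derives the Conley conjecture from the geometry of a covering space, whatever the quantum cohomology may be.

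\subsection{Some history}
Salamon and Zehnder \cite{SZ92} proved the Conley conjecture for weakly non-degenerate maps of symplectically aspherical manifolds. Without non-degeneracy, it is due to Franks and Handel \cite{FH03} for surfaces of positive genus, to Hingston \cite{Hin09} for tori, and to Ginzburg \cite{Gin10} for all symplectically aspherical manifolds. Extensions to Calabi--Yau and negatively monotone manifolds followed, and they are subsumed by a theorem of Ginzburg and G\"urel \cite{GG19}: if $\Per(M)<\infty$, then some $A\in\pi_2(M)$ has
\begin{equation}\label{eq: positive class}
\omega(A)>0\quad\text{and}\quad c_1(A)>0.
\end{equation}

Recently, Bai, Shelukhin, Wilkins and Xu \cite{BSWX26} proved that a manifold carrying a pseudo-rotation is geometrically uniruled. They also obtained infinitely many periodic points for maps having a symplectically degenerate maximum, or an orbit in a non-torsion homology class. In another direction, work on the Hofer--Zehnder conjecture \cite{She22,AL23} gives infinitely many periodic points when the quantum cohomology is semisimple and the map has homologically more fixed points than necessary.

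These results either put a condition on the map or exclude spheres of some kind from $M$. A uniruled manifold, in the sense of Gromov--Witten theory, always has a class as in \eqref{eq: positive class}. To our knowledge, the Conley conjecture was not known for any closed uniruled manifold, not even for $T^2\times S^2$.

\subsection{Main results}
A set is \emph{displaceable} if a compactly supported Hamiltonian diffeomorphism moves it off itself.

\begin{definition}
A \emph{displacing cover} of $M$ is a connected regular cover $\tM\to M$, with residually finite deck group, such that every compact subset of $\tM$ is displaceable in $\tM$.
\end{definition}

Recall that $M^{2n}$ is \emph{semipositive} if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This includes all manifolds of dimension at most six. It also includes all manifolds with $c_1=\lambda\omega$ on $\pi_2(M)$ for some $\lambda\ge0$; we call these \emph{monotone} if $\lambda>0$.

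\begin{thm}\label{thm: main}
Let $M$ be a closed semipositive symplectic manifold with a displacing cover. Then $\Per(M)=\infty$. More precisely, for every $\varphi\in\Ham(M)$ and every prime $p$, infinitely many points of $M$ are initial points of contractible periodic orbits of $\varphi$ whose period is a power of $p$.
\end{thm}

Table~\ref{tab: examples} lists manifolds with a displacing cover. The precise hypotheses are in Proposition~\ref{prop: examples}.

\begin{table}[H]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|p{0.52\textwidth}|p{0.40\textwidth}|}
\hline
$M$ & Semipositive examples\\
\hline\hline
Symplectic fibration over a surface $\Sigma_g$, $g\ge1$ & $S^2$-bundles; $\Sigma_g\times X$, $X$ monotone\\ \hline
Has a loop of symplectomorphisms whose orbits are nonzero in $H_1(M;\R)$ & $T^{2m}\times X$, $X$ monotone\\ \hline
K\"ahler, with a nowhere zero holomorphic $1$-form & All such surfaces and threefolds\\ \hline
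$B\times X$, with $B$ K\"ahler of nonpositive curvature and $\pi_1(B)$ residually finite & $B$ a ball quotient, $X$ monotone\\ \hline
Closed quotient of a noncompact coadjoint orbit & Twistor spaces of hyperbolic $2n$-manifolds, $n\ge3$ \cite{FP10}\\ \hline
\end{tabular}
\caption{Manifolds with a displacing cover.}
\label{tab: examples}
\end{table}

\begin{corollary}\label{cor: products}
The Conley conjecture holds for:
\begin{enumerate}
\item $T^{2m}\times X$ and $\Sigma_g\times X$, where $m,g\ge1$ and $X$ is any closed monotone symplectic manifold;
\item $\Sigma_g\times X$, where $g\ge1$ and $X$ is any closed symplectic four-manifold;
\item every symplectic form on an $S^2$-bundle over $\Sigma_g$, $g\ge1$.
\end{enumerate}
\end{corollary}

In the locally homogeneous setting, flag varieties turn out to be the only exceptions.

\begin{corollary}\label{cor: homogeneous}
Let $\mathcal O$ be a coadjoint orbit of a connected linear semisimple Lie group $L$. Let $\Gamma\subset L$ act on $\mathcal O$ freely and properly discontinuously, with closed semipositive quotient $M$. Then $\Per(M)<\infty$ if and only if $\Gamma$ is trivial, in which case $M$ is a complex flag variety.
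\end{corollary}

\begin{remark}
Semipositivity is used only to have the Floer theory of Sections~\ref{sec: floer} and~\ref{sec: finite} available with classical transversality. We expect that the foundations of \cite{BSWX26} allow one to drop it, but we do not claim this here. Our method does not decide whether an infinite fundamental group alone implies the Conley conjecture.
\end{remark}

\subsubsection{Strategy of the proof}
Earlier proofs of the Conley conjecture use index or action estimates to reduce to a symplectically degenerate maximum. Recapping by a class as in \eqref{eq: positive class} defeats these estimates. We use neither the Conley--Zehnder index, beyond its parity, nor any local analysis of the map.

Suppose that $\varphi$ has finitely many periodic points. By Shelukhin's Smith theory \cite{She22}, see also \cite{CGG22}, the shortest bar in the barcode of $\varphi^{p^i}$ is at least a constant times $p^i$. So there is a long action window in which the Floer differential effectively vanishes. On a large finite cover, the fundamental class then splits in this window into finitely many pieces. The action of each piece can be lowered by a slowly varying Hamiltonian with displaceable support.

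The displacement energies involved are enormous, and we have no control over them. To overcome this, we repeatedly raise the pieces to the $p$th power, and after each step lift them to a window $p$ times longer. In characteristic $p$ their sum remains the fundamental class. The amount by which they can be lowered is multiplied by $p$ at each step, while the displacement energies stay fixed. It follows that the asymptotic spectral invariant of $\varphi$ drops by a definite amount on passing to a finite cover. This can be repeated indefinitely, which is absurd.

Two ingredients have well-known ancestors. Identity \eqref{eq: rearrangement} is a Floer-theoretic form of the rearrangement of a product into conjugates which underlies the partial quasimorphisms of Entov and Polterovich \cite{EP06}. The alternation of $p$th powers and lifts imitates the construction of Teichm\"uller representatives.

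\section{Periodic points and finite covers}

Throughout this section, $p$ is a fixed prime, and Floer homology is taken on closed connected semipositive manifolds.

\subsection{Filtered Floer homology}\label{sec: floer}
We set up notation and list the standard facts that we need; see \cite[Chapter 12]{MS12} and \cite{Ent01,UZ16}. Let
\begin{equation}
\Lambda=\Big\{\sum a_iT^{\lambda_i} : a_i\in\F_p,\ \lambda_i\in\R,\ \lambda_i\to+\infty\Big\}.
\end{equation}
Let $\Lambda_0$ and $\mathfrak m$ consist of the series with nonnegative and positive exponents, respectively.

Let $\G\cong\widetilde{\Ham}(M)\times\R$ be the group of time-dependent Hamiltonians, where two are identified if they have the same mean value and generate paths that are homotopic with fixed endpoints. Pullback to a finite cover $M'$ is a homomorphism. We denote an element of $\G$ and its pullback by the same letter, and use subscripts to indicate where an invariant is computed.

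For non-degenerate $H$, let $C(H)$ be the free $\Lambda_0$-module on the contractible $1$-periodic orbits. Its differential counts Floer trajectories with weight $T^{\text{energy}}$. It is $\Z/2$-graded so that the fundamental class is even. If $H\ge H'$, the continuation map $C(H)\to C(H')$ is defined over $\Lambda_0$, and for $H=H'+\delta$ it is multiplication by $T^\delta$.

For an arbitrary $f\in\G$ represented by $H$, and $s>0$, put
\begin{equation}
W(f)=\varinjlim H_*\big(C(H_1)\big),\qquad W^s(f)=\varinjlim H_*\big(C(H_1)/T^sC(H_1)\big).
\end{equation}
The limits are over non-degenerate $H_1>H$ decreasing to $H$, and they depend only on $f$. We also write $W^\infty=W$. There are reduction maps $W^S(f)\to W^s(f)$ for $S\ge s$. We say that a class \emph{vanishes to order $s$} if its reduction to $W^s(f)$ is zero. Equivalently, it has a representative divisible by $T^s$. A class in $W(f)$ vanishes to order $s$ exactly when it lies in $T^sW(f)$.

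The PSS isomorphism gives a map $W(f)\to H_*(M;\Lambda)$, and we say that a class \emph{represents} its image. The spectral invariant of the fundamental class is
\begin{equation}
c(f)=\inf\big\{a\in\R : T^a[M]\text{ is represented in }W(f)\big\}.
\end{equation}

\begin{itemize}
\item[(F1)] The pair-of-pants products $W^s(f)\otimes W^s(g)\to W^s(fg)$ are induced by $\Lambda_0$-bilinear chain maps. They are associative, and compatible with reduction and with the quantum product. The group $W(1)=H_*(M;\mathfrak m)$ embeds in $H_*(M;\Lambda)$. For $a>0$, its element $T^a[M]$ acts as multiplication by $T^a$.

\item[(F2)] Transport of Floer data gives isomorphisms $W^s(f)\to W^s(g^{-1}fg)$, written $x\mapsto x^g$. They form a right action of $\G$ which respects products and reduction. If $y\in W^s(g)$ is even, then
\begin{equation}\label{eq: commutativity}
y^g=y\qquad\text{and}\qquad x\cdot y=y\cdot x^g.
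\end{equation}

\item[(F3)] Let $g$ be generated by a Hamiltonian $G\le0$, let $a>0$, and let $\sigma\in W(g)$ be the image of $T^a[M]$ under continuation. Then $x\cdot\sigma=T^a\kappa(x)$, where $\kappa\colon W^s(f)\to W^s(fg)$ is the continuation map.

\item[(F4)] We have $c(fg)\le c(f)+c(g)$, and $c(f)\ge\min H$ if $H$ represents $f$. Adding a constant to $H$ adds the same constant to $c(f)$. If $g$ is generated by a Hamiltonian supported in a displaceable compact set, then $c(g)$ is at most the displacement energy of that set \cite{Ush10}.
\end{itemize}

The first identity in \eqref{eq: commutativity} says that a full rotation of the cylinder acts trivially. In the second, both sides count sections of the same flat Hamiltonian fibration over a pair of pants, trivialized along two systems of arcs which differ by a half twist.

We note three consequences. First, if $x\in W^S(f)$ and $y\in W^S(g)$ vanish to orders $s$ and $s'$, with $s+s'\le S$, then $x\cdot y$ vanishes to order $s+s'$. Second, even elements of $W^S(f)$ commute with each other, by \eqref{eq: commutativity}. As the characteristic is $p$, this gives
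\begin{equation}\label{eq: frobenius}
(x\pm y)^p=x^p\pm y^p\quad\text{in }W^S(f^p),\qquad\text{for even }x,y\in W^S(f).
\end{equation}
Third, the \emph{asymptotic spectral invariant}
\begin{equation}
\mu(f)=\lim_{k\to\infty}\frac{c(f^k)}{k}
\end{equation}
exists, and $\mu(f^k)=k\mu(f)$ for $k\ge1$. If $H$ represents $f$, then
\begin{equation}\label{eq: lower bound}
\mu_{M'}(f)\ge\min H\qquad\text{for every finite cover }M'.
\end{equation}

The complex $C(H)$ is a direct sum of copies of $\Lambda_0$ with zero differential and of complexes $T^b\colon\Lambda_0\to\Lambda_0$. The numbers $b$ are its \emph{bar lengths}. List them in decreasing order, followed by zeros. Each entry of this list changes by at most $2\delta$ if $H$ is changed by at most $\delta$, or if $C(H)$ is replaced by a free subcomplex of $T^{-\delta}C(H)$ containing $T^\delta C(H)$; see \cite{UZ16}. So bar lengths are defined for every $f\in\G$ by continuity. Let $\beta(f)\in[0,\infty]$ be the infimum of the nonzero bar lengths of $f$.

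\begin{lemma}\label{lem: lifting}
If $0<s\le S<\infty$ and $S\le\beta(f)$, then the reduction map $W^S(f)\to W^s(f)$ is surjective.
\end{lemma}

\begin{proof}
Represent a given class by a chain in $C(H_1)$, and choose $\eta>0$ with $H_1-\eta>H$. Take a non-degenerate $H_2$ between $H$ and $H_1-\eta$, so close to $H$ that each of its bar lengths is less than $\eta$ or greater than $S-\eta$. In $C(H_2)$, our class is represented by $T^\eta y$, with $dy$ divisible by $T^s$.

Consider a summand $T^b\colon\Lambda_0\to\Lambda_0$ with $b<\eta$. The component of $T^\eta y$ along its source is divisible by $T^{\eta+s-b}$, hence by $T^s$. We may thus delete all these components without changing the class in $W^s(f)$. The boundary of the remaining chain is divisible by $T^S$.
\end{proof}

\subsection{Hamiltonians with finitely many orbits}\label{sec: finite}
Suppose that $f$, represented by $H$, has finitely many contractible $1$-periodic orbits $o_1,\dots,o_r$. We recall the reduction of the Floer complex to local Floer homology \cite{She22,AL23}, keeping track of covers. The lifts of the $o_i$ to a cover will be called \emph{sites}.

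Fix an almost complex structure and small disjoint tubular neighborhoods $U_i\subset S^1\times M$ of the orbits. By the usual crossing energy estimate, there is $\varepsilon=\varepsilon(f)>0$ with the following property. For all sufficiently $C^\infty$-small regular perturbations $(H_1,J)$, every contractible $1$-periodic orbit, and every Floer trajectory of energy less than $2\varepsilon$ between such orbits, lies in some $U_i$.

Given $0<\delta<\varepsilon/4$, choose such a perturbation with $H<H_1<H+\delta$. We also require the action of each orbit $o$ in $U_i$ to be within $\delta$ of that of $o_i$, for compatible cappings. Lift $(H_1,J)$ to a finite cover $M'$, where it is still regular, and write $C$ for the Floer complex there. Each generator of $C$ lies near a unique site.

Multiply each generator lying over an orbit $o\subset U_i$ by $T^{\mathcal A(o_i)-\mathcal A(o)}$, where $\mathcal A$ denotes the action. The new generators span a complex $C^\flat$ with
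\begin{equation}\label{eq: lattices}
T^\delta C\subset C^\flat\subset T^{-\delta}C.
\end{equation}
In the new basis, $d=d_0+d_1$. Here $d_0$ is a matrix over $\F_p$, namely the direct sum over the sites of the local Floer differentials, and $d_1$ is divisible by $T^\varepsilon$.

Choose a deformation retraction $(\iota,\pi,h)$ of each local complex onto its homology over $\F_p$. Let $E$ be the sum of the local Floer homologies of all sites, tensored with $\Lambda_0$. With a suitable sign convention for $h$, the homological perturbation lemma gives a differential $D$ on $E$ and a homotopy equivalence $I\colon(E,D)\to C^\flat$ over $\Lambda_0$:
\begin{equation}\label{eq: perturbation}
I=\sum_{j\ge0}(hd_1)^j\iota,\qquad D=\pi d_1I.
\end{equation}
We call $(E,D)$ the \emph{reduced complex}.

\begin{lemma}\label{lem: reduced}
The following hold on every finite cover $M'$.
\begin{enumerate}
\item $\beta_{M'}(f)\ge\varepsilon$.
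\item $D$ is divisible by $T^S$ whenever $S+4\delta\le\beta_{M'}(f)$.
\item For each $S>0$ there is $R$, depending on $(H_1,J)$ but not on $M'$, such that if $v\in E$ belongs to a single site, then modulo $T^SC^\flat$ the chain $I(v)$ involves only orbits within distance $R$ of that site.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero bar lengths of $C^\flat$ are the bar lengths of $D$. They are at least $\varepsilon$, since $T^\varepsilon$ divides $D$. By \eqref{eq: lattices}, the lists of bar lengths of $C^\flat$ and of $f$ differ by at most $4\delta$. Letting $\delta\to0$ proves (1). As $4\delta<\varepsilon$, each bar of $D$ corresponds to a nonzero bar of $f$, which proves (2).

For (3), only the terms with $j\le S/\varepsilon$ in \eqref{eq: perturbation} matter, and $\iota$ and $h$ preserve sites. Modulo $T^S$, the map $d_1$ counts the lifts of finitely many trajectories in $M$. These lifts have uniformly bounded diameter.
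\end{proof}

Call a fixed point \emph{contractible} if its orbit is.

\begin{definition}
An element $f\in\G$ is \emph{$p$-stable} if
\begin{itemize}
\item the iterates $f^{p^i}$, $i\ge0$, all have the same finite set of contractible fixed points, and
\item at these points, no eigenvalue of the linearization of $f$, other than $1$, is a root of unity of $p$-power order.
\end{itemize}
\end{definition}

This property passes to $f^p$ and to finite covers, and it is unaffected by adding a constant to the Hamiltonian. It implies that no non-contractible $1$-periodic orbit has a contractible $p$th iterate. The next statement is our only input from equivariant Floer theory.

\begin{proposition}[Shelukhin]\label{prop: smith}
If $f$ is $p$-stable, then $\beta(f^p)\ge p\,\beta(f)$.
\end{proposition}

\begin{proof}
We recall how this is read off from the proof of the Smith inequality for barcodes, given in \cite{She22} for monotone and in \cite{AL23} for semipositive manifolds; compare \cite{CGG22}.

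Let $B=\dim H_*(M;\F_p)$, and let $b_1,\dots,b_K$ be the nonzero bar lengths of $f$. The reduced complex of $f$ has rank $B+2K$. By the persistence of local Floer homology under admissible iterations \cite[Theorem 1.1]{GG10}, used with $\F_p$ coefficients as in \cite{She22}, the reduced complex $(E,D)$ of $f^p$ has the same rank.

It is shown in \cite{She22,AL23} that the bar lengths of $D$ are exactly those of $f^p$, and that the $\Z/p$-equivariant Floer differential induces a differential $\widehat D$ on $(E\oplus E)[[u]]$ with two properties. First, the diagonal blocks of $\widehat D$ at $u=0$ are $\pm D$. Second, after extending the ground field to $\F_p((u))$, the homology of $\widehat D$ has rank $2B$, and its nonzero bar lengths are $pb_1,\dots,pb_K$, each taken twice. The second property comes from the equivariant pair-of-pants product \cite{Sei15,SZ21}.

These summands account for the whole rank $2B+4K$, so $\widehat D$ has no bar of length zero. Hence all entries of $\widehat D$ are divisible by $T^{p\beta(f)}$, and so are those of $D$. (If $K=0$, this means that $\widehat D=0$.)
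\end{proof}

\subsection{Splitting the fundamental class on a large cover}
We will use Hamiltonians which vary very slowly, and we need a bound on the associated continuation trajectories. Let $(H_1,J)$ be regular Floer data on $M$, and let $s>0$. Fix a function $\lambda\ge0$ on $S^1$ with integral one, and a nondecreasing function $b$ on $\R$ which equals $0$ near $-\infty$ and $1$ near $+\infty$. For a function $\chi\colon M'\to[0,1]$ on a finite cover, consider the monotone homotopy
\begin{equation}\label{eq: homotopy}
H^\rho_t=H_{1,t}-(s+1)\,b(\rho)\lambda(t)\chi,\qquad\rho\in\R.
\end{equation}

\begin{lemma}\label{lem: diameter}
There are $\tau,R'>0$, independent of $M'$, with the following property. If $\|d\chi\|_{C^3}\le\tau$, then $H^{+\infty}$ is non-degenerate. Moreover, for almost complex structures sufficiently close to $J$, every continuation trajectory of \eqref{eq: homotopy} between contractible orbits with energy at most $s$ has diameter at most $R'$.
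\end{lemma}

\begin{proof}
All covers of $M$ have the same bounded local geometry. As $\tau\to0$, the vector fields of $H^\rho$ approach that of $H_1$, uniformly in $\rho$ and $M'$. This gives the non-degeneracy.

By Gromov compactness, there is $\hbar>0$ such that the following holds for small $\tau$. If a trajectory $w$ has energy less than $\hbar$ on $[j-1,j+2]\times S^1$, then its restriction to $[j,j+1]\times S^1$ is uniformly close to a single contractible $1$-periodic orbit of $H_1$. Call such an integer $j$ good. The orbits of $H_1$ are uniformly separated in $S^1\times M'$, so consecutive good integers give the same orbit.

At most $3s/\hbar$ integers are not good. For each of them, the graph of $w$ over $[j-1,j+2]\times S^1$ is a holomorphic curve in a manifold of bounded geometry, and its area is bounded in terms of $s$. The monotonicity lemma then bounds the diameter of $w([j,j+1]\times S^1)$. Thus the connected image of $w$ is the union of boundedly many sets of bounded diameter.
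\end{proof}

From now on, $\tM\to M$ is a displacing cover with deck group $\Gamma$. An \emph{intermediate cover} is a quotient of $\tM$ by a subgroup of finite index in $\Gamma$. It is again semipositive, and it has $\tM$ as a displacing cover.

\begin{proposition}\label{prop: splitting}
Suppose that $f$ has finitely many contractible fixed points, that $c(f)<0$, and that $0<s\le S<\beta_{M'}(f)-\eta$ for some $\eta>0$ and all intermediate covers $M'$. Then, on some intermediate cover $M'$, there are
\begin{itemize}
\item an even class $\xi\in W(f)$ representing $[M']$,
\item finitely many even classes $x_\alpha\in W^S(f)$,
\item elements $g_\alpha$ generated by autonomous Hamiltonians with displaceable supports, and even classes $\sigma_\alpha\in W(g_\alpha)$ representing $T^{s/2}[M']$,
\end{itemize}
such that $\xi=\sum_\alpha x_\alpha$ in $W^S(f)$, and each $x_\alpha\cdot\sigma_\alpha$ vanishes to order $s$.
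\end{proposition}

\begin{proof}
\emph{Step 1: splitting by sites.} Represent $f$ by a Hamiltonian $H$ which vanishes on a time interval containing the support of $\lambda$. We place this interval so that $H+\lambda G$ represents $fg$ whenever an autonomous $G$ generates $g$. Choose $\delta$ and $(H_1,J)$ as in Section~\ref{sec: finite}, with
\begin{equation}
4\delta<\min\{\varepsilon,\ \eta,\ -c(f)\}.
\end{equation}
Then $c(H_1)<-3\delta$, so $[M]$ is represented by an even cycle in $T^{3\delta}C(H_1)$.

Let $M'$ be an intermediate cover, to be specified in Step 2. Sending an orbit to the sum of its lifts is a chain map. It takes the PSS cycle of $[M]$ to that of $[M']$, because a Floer cylinder or cap lifts uniquely once a lift of one asymptotic orbit is given. Hence $[M']$ is represented by an even cycle in $T^{3\delta}C\subset T^{2\delta}C^\flat$. Let $\xi$ be its class in $W(f)$.

Since $I$ is a homotopy equivalence, this cycle is homologous in $T^{2\delta}C^\flat\subset C$ to $I(v)$ for some even $v\in T^{2\delta}E$. Write $v=\sum_\alpha v_\alpha$, where $\alpha$ runs over the sites in $M'$. By Lemma~\ref{lem: reduced}(2),
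\begin{equation}
dI(v_\alpha)=I(Dv_\alpha)\in T^{S+2\delta}C^\flat\subset T^SC.
\end{equation}
So $I(v_\alpha)$ defines a class $x_\alpha\in W^S(f)$, and $\xi=\sum x_\alpha$ there. By Lemma~\ref{lem: reduced}(3), $x_\alpha$ has a representative involving only orbits within distance $R$ of $\alpha$. The constant $R$ does not depend on $M'$.

\emph{Step 2: choice of the cover.} Let $\tau$ and $R'$ be as in Lemma~\ref{lem: diameter}. Choose one lift to $\tM$ of each orbit $o_i$. There is a compactly supported function $\chi\colon\tM\to[0,1]$ which equals $1$ on the $(R+R'+1)$-neighborhood of these lifts and has $\|d\chi\|_{C^3}\le\tau$. To obtain it, compose a smoothing of the distance from a point with a sufficiently slow cutoff function.

By hypothesis, a compactly supported Hamiltonian on $\tM$ displaces the support of $\chi$. Let $K$ be a compact neighborhood of both supports. Only finitely many $\gamma\in\Gamma\setminus\{1\}$ satisfy $\gamma K\cap K\ne\emptyset$. By residual finiteness, some normal subgroup $\Gamma'$ of finite index contains none of them. Put $M'=\Gamma'\backslash\tM$. Every translate of $K$ embeds in $M'$.

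Pushing forward translates of $\chi$, we obtain a function $\chi_\alpha$ on $M'$ for each site $\alpha$. It equals $1$ on the $(R+R'+1)$-neighborhood of $\alpha$, it satisfies $\|d\chi_\alpha\|_{C^3}\le\tau$, and its support is displaceable in $M'$. Let $g_\alpha$ be generated by $-(s+1)\chi_\alpha$, and let $\sigma_\alpha$ be the image of $T^{s/2}[M']$ under continuation.

\emph{Step 3: lowering the pieces.} By (F3), it suffices to show that the continuation map of \eqref{eq: homotopy}, with $\chi=\chi_\alpha$, sends each orbit within distance $R$ of $\alpha$ to a chain divisible by $T^s$. A continuation trajectory $w$ of energy $\mathcal E(w)$ is counted with weight $T^{a(w)}$, where
\begin{equation}\label{eq: weight}
a(w)=\mathcal E(w)+(s+1)\int_{\R\times S^1}b'(\rho)\lambda(t)\,\chi_\alpha\big(w(\rho,t)\big)\,d\rho\,dt.
\end{equation}
Suppose that $w$ starts at such an orbit and that $a(w)\le s$. Then $\mathcal E(w)\le s$, so by Lemma~\ref{lem: diameter} the image of $w$ lies in $\{\chi_\alpha=1\}$. But then \eqref{eq: weight} gives $a(w)\ge s+1$, a contradiction.
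\end{proof}

\subsection{Taking $p$th powers}
The pieces $x_\alpha$ exist only in a bounded action window. The displacement energies of the supports of the $\chi_\alpha$ may be far larger than the length of this window. We now propagate the splitting to arbitrarily long windows, without changing the cover or the supports.

\begin{lemma}\label{lem: powers}
Let $x\in W^{ps}(f)$ and $\sigma\in W(g)$ be even. If $x\cdot\sigma$ vanishes to order $s$, then $x^p\cdot\sigma^p=0$ in $W^{ps}(f^pg^p)$.
\end{lemma}

\begin{proof}
By \eqref{eq: commutativity}, we have $x\cdot\sigma^j=\sigma^j\cdot x^{g^j}$ and $\sigma^{g^j}=\sigma$. Therefore
\begin{equation}
x^{j+1}\cdot\sigma^{j+1}=x^j\cdot\sigma^j\cdot(x\cdot\sigma)^{g^j}.
\end{equation}
By induction,
\begin{equation}\label{eq: rearrangement}
x^p\cdot\sigma^p=(x\cdot\sigma)\cdot(x\cdot\sigma)^g\cdots(x\cdot\sigma)^{g^{p-1}}.
\end{equation}
Each of the $p$ factors on the right vanishes to order $s$.
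\end{proof}

\begin{proposition}\label{prop: drop}
Suppose that $f$ is $p$-stable, that $c(f)<0$, and that $\beta_{M'}(f)\ge2ps>0$ for all intermediate covers $M'$. Then $\mu_{M'}(f)\le-s/2$ for some intermediate cover $M'$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop: splitting} with $S=ps$. We work on the resulting cover $M'$ for the rest of the proof. The letter $m$ will denote a power of $p$. Proposition~\ref{prop: smith}, applied on $M'$, gives
\begin{equation}\label{eq: gap}
\beta(f^m)\ge mps.
\end{equation}

\emph{Step 1: propagation.} We claim that for every $m$ there are even classes $x_{\alpha,m}\in W^{mps}(f^m)$ such that
\begin{itemize}
\item[(a)] $\xi^m-\sum_\alpha x_{\alpha,m}$ vanishes to order $ms$;
\item[(b)] each $x_{\alpha,m}\cdot\sigma_\alpha^m$ vanishes to order $ms$.
\end{itemize}
For $m=1$, take $x_{\alpha,1}=x_\alpha$. Assume the claim for $m$. The $p$th power of the class in (a) vanishes to order $mps$. So \eqref{eq: frobenius} gives
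\begin{equation}\label{eq: step a}
\xi^{mp}=\sum_\alpha x_{\alpha,m}^p\quad\text{in }W^{mps}(f^{mp}).
\end{equation}
By (b) and Lemma~\ref{lem: powers},
\begin{equation}\label{eq: step b}
x_{\alpha,m}^p\cdot\sigma_\alpha^{mp}=0\quad\text{in }W^{mps}(f^{mp}g_\alpha^{mp}).
\end{equation}
By Lemma~\ref{lem: lifting} and \eqref{eq: gap} for $mp$, the class $x_{\alpha,m}^p$ lifts to an even class $x_{\alpha,mp}\in W^{mp^2s}(f^{mp})$. For any choice of lifts, \eqref{eq: step a} and \eqref{eq: step b} are exactly (a) and (b) for $mp$.

\emph{Step 2: displacement.} All powers of $g_\alpha$ are generated by Hamiltonians supported in the same displaceable set, and there are finitely many $\alpha$. By (F4), there is a constant $e>0$ with $c(g_\alpha^{-m})<e$ for all $\alpha$ and $m$. Choose $y_{\alpha,m}\in W(g_\alpha^{-m})$ representing $T^e[M']$.

The product $\sigma_\alpha^m\cdot y_{\alpha,m}$ lies in $W(1)$ and represents $T^{e+ms/2}[M']$. By (F1), it acts as multiplication by $T^{e+ms/2}$. Multiplying (b) by $y_{\alpha,m}$, we find that $T^{e+ms/2}x_{\alpha,m}$ vanishes to order $ms$. By (a), so does $T^{e+ms/2}\xi^m$.

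This last class lies in $W(f^m)$, so it equals $T^{ms}\xi'$ for some $\xi'\in W(f^m)$. As $\xi^m$ represents $[M']$, the class $\xi'$ represents $T^{e-ms/2}[M']$. Hence
\begin{equation}
c_{M'}(f^m)\le e-\frac{ms}{2}.
\end{equation}
Divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Suppose that the set of points in the statement is finite. For large $j$, all of them are contractible fixed points of $\varphi^{p^j}$. Increasing $j$ turns all eigenvalues of $p$-power order into $1$. Thus some iterate $\varphi^{p^j}$ is generated by a $p$-stable element $f\in\G$. Let $\varepsilon=\varepsilon(f)$ be as in Section~\ref{sec: finite}. Lemma~\ref{lem: reduced}(1) and Proposition~\ref{prop: smith} give
\begin{equation}\label{eq: uniform gap}
\beta_{M'}(f^k)\ge k\varepsilon
\end{equation}
for every power $k$ of $p$ and every finite cover $M'$.

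Let $M_0$ be any intermediate cover, and let $k$ be a power of $p$. Subtract the constant $c_{M_0}(f^k)+1$ from a Hamiltonian representing $f^k$. The resulting element is $p$-stable, has spectral invariant $-1$ on $M_0$, and has the same bar lengths as $f^k$. By \eqref{eq: uniform gap}, we may apply Proposition~\ref{prop: drop} to it on $M_0$, with $s=k\varepsilon/(2p)$. We obtain an intermediate cover $M_1$ with
\begin{equation}
k\,\mu_{M_1}(f)\le c_{M_0}(f^k)+1-\frac{k\varepsilon}{4p}.
\end{equation}
Since $c_{M_0}(f^k)/k\to\mu_{M_0}(f)$, choosing $k$ large gives
\begin{equation}
\mu_{M_1}(f)\le\mu_{M_0}(f)-\frac{\varepsilon}{5p}.
\end{equation}

The constant $\varepsilon$ does not depend on $M_0$. Repeating the argument produces intermediate covers on which $\mu(f)$ is arbitrarily negative. This contradicts \eqref{eq: lower bound}.
\end{proof}

\subsection{Manifolds with a displacing cover}
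It remains to justify Table~\ref{tab: examples}.

\begin{proposition}\label{prop: examples}
A closed connected symplectic manifold $M$ has a displacing cover in each of the following cases.
\begin{enumerate}
\item There is a submersion $M\to\Sigma_g$, $g\ge1$, with connected symplectic fibers.
\item There is a loop of symplectomorphisms of $M$ whose orbits are nonzero in $H_1(M;\R)$.
\item $M$ is K\"ahler and carries a nowhere zero holomorphic $1$-form.
\item $M=B\times X$, where $B$ is a K\"ahler manifold of positive dimension and nonpositive sectional curvature, and $\pi_1(B)$ is residually finite.
\item $M=\Gamma\backslash\mathcal O$, where $\mathcal O$ is a noncompact coadjoint orbit of a connected linear Lie group $L$, and $\Gamma\subset L$ acts freely and properly discontinuously.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to displace a given compact set by a Hamiltonian isotopy of $\tM$ with arbitrary support, since the Hamiltonian can be cut off away from the trace of that set. The deck groups below are surface groups, finitely generated linear groups, or residually finite by assumption. All of these are residually finite.

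(1) Let $\tM$ be the pullback of the universal cover of $\Sigma_g$. On the latter choose global coordinates $(a,b)\in\R^2$ with $da$ bounded in the lifted metric. For $g=1$, take linear coordinates. For $g>1$, take $a=\log\operatorname{Im}z$ and $b=\operatorname{Re}z$ on the upper half plane.

The Hamiltonian vector field of $a$ on $\tM$ is bounded, hence complete, and its flow preserves $a$. The symplectic orthogonal of each fiber projects isomorphically to the base, so $\{a,b\}$ is nowhere zero. Thus $b$ is strictly monotone along the flow, with speed bounded below on the compact set $\{|a|,|b|\le R\}$. This set is therefore displaced after a sufficiently long time.

(2) Let $\tM$ be the maximal free abelian cover. Every closed $1$-form on $M$ becomes exact on $\tM$, so the loop lifts to a Hamiltonian isotopy. This isotopy ends at a deck transformation of infinite order, a suitable power of which displaces any given compact set.

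(3) Use the same cover, on which the given form is $d(a+ib)$. The Hamiltonian vector field of $a$ is lifted from $M$. The derivative of $b$ along it is $\pm|da|^2$, which is bounded away from zero. So its flow displaces every compact set.

(4) By a theorem of McDuff \cite{McD88}, the universal cover of $B$ is symplectomorphic to a symplectic vector space. Take $\tM=\widetilde B\times X$ and use translations.

(5) Take $\tM=\mathcal O$. The group $\Gamma$ is infinite, and it is finitely generated, being a quotient of $\pi_1(M)$. By proper discontinuity, some element of $\Gamma$ displaces any given compact set. A path in $L$ from the identity to this element gives a Hamiltonian isotopy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: products}]
All these manifolds are monotone or of dimension at most six. Products with a torus fall under case (2) of Proposition~\ref{prop: examples}, and products with a surface under case (1). Every symplectic form on an $S^2$-bundle over a surface is compatible with a ruling \cite{LM96}, so case (1) applies to it as well. The claims now follow from Theorem~\ref{thm: main}.
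\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: homogeneous}]
If $\Gamma$ is infinite, then $\mathcal O$ is noncompact. Proposition~\ref{prop: examples}(5) and Theorem~\ref{thm: main} then give $\Per(M)=\infty$.

If $\Gamma$ is finite, then $\mathcal O$ is compact. It is therefore a coadjoint orbit of the product of the compact factors of $L$, that is, a complex flag variety. Its Euler characteristic is nonzero, so every element of $L$ has a fixed point on it, and $\Gamma$ is trivial. The periodic points of a topological generator of a maximal torus of the compact factors are the finitely many fixed points of that torus.
\end{proof}

\end{document}
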